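\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\Sy}{\mathrm S}
\newcommand{\sh}{\mathsf h}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[BBE equation with large data]
{Global large-data solutions of Boltzmann-Bose-Einstein equation and incompressible Navier-Stokes limit down to the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard sphere Boltzmann-Bose-Einstein (BBE) equation on the three-dimensional torus, with no smallness or symmetry assumption. We prove that its cubic collision operator, once renormalized, is controlled by mass, energy and entropy dissipation. This gives global measure-valued renormalized solutions, with a defect measure, for all data of finite mass and energy. They agree with the classical solution for as long as it exists. At every temperature above the critical one, their fluctuations converge in the diffusive scaling to Leray solutions of the incompressible Navier-Stokes-Fourier equations. At the critical temperature itself the viscosity is finite and positive, and the limit is a dissipative solution of the Navier-Stokes equations, hence the smooth solution whenever there is one.
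\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent{\sl AMS Subject Classification (2020):} 35Q20, 35Q30, 82C40.

\section{Introduction}

The kinetic equation for a dilute Bose gas is due to Nordheim \cite{No} and Uehling-Uhlenbeck \cite{UU}. Collisions favor states that are already occupied. This makes the equation cubic and allows mass to condense. The present paper deals with its Cauchy problem and its incompressible limit for data of arbitrary size.

\subsection{Boltzmann-Bose-Einstein equation}
Let $\T^3$ be a flat torus, with $dx$ of total mass one, and let $\ep>0$ be the Knudsen number. For hard spheres, the BBE equation in the diffusive scaling is
\begin{equation}\label{BBE}
\mathsf Tf:=\ep\partial_tf+v\cdot\nabla_xf=\ep^{-1}Q(f),\qquad f|_{t=0}=f_0\ge0,\qquad (x,v)\in\T^3\times\R^3,
\end{equation}
where
\[
Q(f)(v_1)=\int_{\R^3\times\mathbb S^2}|v_1-v_2|(G'-G)\,d\sigma dv_2,\quad
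G=f_1f_2(1+f_3)(1+f_4),\quad G'=f_3f_4(1+f_1)(1+f_2).
\]
Here $f_i=f(v_i)$ and $v_{3,4}=\frac12(v_1+v_2\pm|v_1-v_2|\sigma)$. With $d\Omega=|v_1-v_2|\,d\sigma dv_1dv_2$ and $\Sy\psi=\psi_1+\psi_2-\psi_3-\psi_4$, we have
\begin{equation}\label{weak}
\int Q(f)\psi\,dv=-\frac14\int(G-G')\,\Sy\psi\,d\Omega .
\end{equation}
When $\psi=\psi(v,s)$ also depends on the occupation number $s$, we understand $\psi_i=\psi(v_i,f_i)$. The entropy dissipation dominates the functional
\[
D(f):=\int(\sqrt G-\sqrt{G'})^2d\Omega\le\frac14\int(G-G')\log\frac G{G'}\,d\Omega .
\]

\subsection{Well-posedness of quantum Boltzmann equations}
Global solutions for large inhomogeneous data were constructed by DiPerna-Lions \cite{DL} for classical particles, and by Dolbeault \cite{Do} and Lions \cite{Li} for fermions. Neither theory applies to bosons. There is no exclusion principle to bound $f$, and the entropy is sublinear, so it does not prevent concentration. Moreover the loss term divided by $1+f$ is still quadratic in $f$, while $f$ is only integrable in $x$.

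For homogeneous isotropic data, Lu \cite{Lu1,Lu2} built a global theory of measure solutions. Finite time blow-up and condensation are proved in Escobedo-Vel\'azquez \cite{EV}; see Luo-Liu \cite{LL} for recent progress. For homogeneous anisotropic data, Briant-Einav \cite{BE} obtained local solutions, and Li-Lu \cite{LiLu} global ones under a smallness condition. In the inhomogeneous case, global solutions are known near equilibrium or vacuum \cite{OW,Zh,HJZ}. Arkeryd-Nouri \cite{AN} treat large data for strongly cut-off kernels, up to a possible blow-up time.

\subsection{Hydrodynamic limits of quantum Boltzmann equations}
Bardos-Golse-Levermore \cite{BGL} proposed to derive Leray solutions of the Navier-Stokes equations from the classical Boltzmann equation using only the physical bounds. After work of Lions-Masmoudi \cite{LM2} and others, this was achieved by Golse-Saint-Raymond \cite{GSR1,GSR2}; see also \cite{LeM}. For quantum gases, perturbative limits are proved in \cite{JXZ,JWZ} for fermions and in \cite{CHH} for a Fokker-Planck model.

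The closest earlier work is that of He-Jiang-Zhou \cite{HJZ}, who obtained the Navier-Stokes-Fourier limit of \eqref{BBE} in the whole space. Their fluctuations are small in $H^2_xL^2_v$, and the admissible size tends to zero at the critical temperature.

\subsection{Temperature in Boltzmann-Bose-Einstein equation}
After a dilation of $t,x,v$, the Bose-Einstein equilibria at rest are
\[
M=\frac m{1-m},\qquad m=e^{-\ell},\qquad \ell=\lambda+\frac{|v|^2}2,\qquad\lambda\ge0 .
\]
The temperature is above the critical one if $\lambda>0$, and is critical if $\lambda=0$. Below it the equilibrium contains a Dirac mass \cite{Lu2}. Put $\varrho=\int M\,dv$ and $N=\sqrt{M(1+M)}$. The relative entropy is
\[
H(f)=\iint h(f)\,dxdv,\qquad h(s)=\ell s+s\log s-(1+s)\log(1+s)+\log(1+M)\ge0 .
\]
We use the pairings
\[
\la\phi,\phi'\ra=\int\phi\phi'N^2dv,\qquad [Z,Z']=\frac14\int ZZ'\,N_1N_2N_3N_4\,d\Omega .
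\]
Let $B=v\otimes v-\frac13|v|^2I$. If $\lambda>0$, let $\zeta=\frac12|v|^2-K_A$, where the constant $K_A>0$ is fixed by $\la\zeta,|v|^2\ra=0$, and put $A=v\zeta$ and $C_A=\la\zeta,\zeta\ra$. For $Z=A$ or $B$, let $\hat Z$ solve $[\Sy\hat Z,\Sy\phi]=\la Z,\phi\ra$ for all $\phi$. The viscosity and the heat conductivity are
\[
\mu_\lambda=\la\hat B_{12},B_{12}\ra\quad(\lambda\ge0),\qquad \kappa_\lambda=\la\hat A_1,A_1\ra\quad(\lambda>0).
\]
At $\lambda=0$ one has $\int N^2dv=\infty$, as observed in \cite{HJZ}. Nevertheless $0<\mu_0<\infty$, by Lemma \ref{hardy}.

\subsection{Global solutions and main results}
Everything rests on the following inequality.

\begin{thm}\label{thm-est}
Let $\psi\in C^1_c(\R^3\times[0,\infty))$. There is a constant $C$, depending only on the support of $\psi$, such that for every $0\le g\in L^1(\R^3)$, with $G,G'$ formed from $g$,
\[
\int|G-G'|\,|\Sy\psi|\,d\Omega\le C\|\psi\|_{C^1}\Big(D(g)+D(g)^{1/2}\Big(\int\jv^{3/2}g\,dv\Big)^{1/2}\Big).
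\]
\end{thm}

The physical bounds make the right-hand side locally integrable in $(t,x)$. To construct solutions, we cap the occupation numbers that take part in collisions:
\begin{equation}\label{trunc}
\mathsf Tf^n=\ep^{-1}Q(g^n),\qquad g^n=\min(f^n,ne^{-|v|}),\qquad f^n|_{t=0}=f_0 .
\end{equation}
This problem has a unique global solution (Proposition \ref{prop-tr}). A \emph{limit solution} of \eqref{BBE} is a measure $F$ on $[0,\infty)\times\T^3\times\R^3$ which is the weak-$*$ limit of $f^{n_j}$ for some $n_j\to\infty$. By a \emph{classical solution} on $[0,T]$ we mean a mild solution with $0\le f\le Ce^{-|v|}$.

\begin{thm}\label{thm-ex}
Let $f_0\ge0$ and $\jv^2f_0\in L^1(\T^3\times\R^3)$. Limit solutions exist. Each has the form $F=F_t\,dt$, where $F_t$ has the mass and momentum of $f_0$ and at most its energy. If there is a classical solution on $[0,T]$, then $F$ equals it there.

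Moreover there are probability measures $\nu_{t,x,v}$ on $[0,\infty)$ and $\pi_{t,x,v_1,\dots,v_4}$ on $[0,\infty)^4$, and nonnegative measures $\mathfrak m=\mathfrak m_t(dxdv)\,dt$ and $\mathfrak d(dtdx)$, with the following properties. An overline denotes integration of the occupation numbers against $\nu$ or $\pi$.
\begin{enumerate}
\item[(i)] $F=\overline f+\mathfrak m$. Every three-dimensional marginal of $\pi$ is the product of the corresponding $\nu_{t,x,v_i}$. In particular $\overline{G-G'}$ is the function $G-G'$ formed from $\overline f$.
\item[(ii)] For any $\lambda\ge0$ and almost every $t$,
\[
\iint\overline{h(f)}(t)\,dxdv+\int\ell\,d\mathfrak m_t+\frac1{\ep^2}\Big(\int_0^t\!\!\int\overline{D(f)}\,dxds+\mathfrak d([0,t]\times\T^3)\Big)\le H(f_0).
\]
\item[(iii)] For every smooth compactly supported $\Theta(t,x,v,s)$, with $\psi=\partial_s\Theta$, and every $0<\delta\le1$,
\begin{multline*}
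\Big|\ep\iiint\overline{\mathsf T\Theta}+\ep^2\iint\Theta(0,x,v,f_0)-\frac14\iiint\overline{(G-G')\Sy\psi}\,d\Omega dxdt\Big|\\
\le C\int\|\psi(t,x)\|_{C^1}\big(\delta^{-1}d\mathfrak d+\delta\jv^{3/2}d\mathfrak m\big).
\end{multline*}
All integrals converge absolutely, and $C$ depends only on the support of $\Theta$.
\end{enumerate}
\end{thm}

Thus the renormalized equation holds up to a defect carried by the anomalous entropy dissipation $\mathfrak d$. The concentration measure $\mathfrak m$ plays the role of the condensate. We now let $\ep\to0$ along a sequence.

\begin{thm}\label{thm-Leray}
Let $\lambda>0$, and let $F^\ep$ be limit solutions with data $f_0^\ep$ such that $H(f_0^\ep)=O(\ep^2)$. Suppose that $\ep^{-1}(f_0^\ep-M)\to N^2\varphi_0$ in distributions, where $\varphi_0\in L^2(N^2dvdx)$ and $\int\la|v|^2,\varphi_0\ra dx=0$. Then, along a subsequence,
\[
\ep^{-1}(F^\ep-M)\to N^2(u\cdot v+\theta\zeta)\quad\text{in distributions}.
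\]
Here $(u,\theta)$ is a global weak solution of
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\varrho(\partial_tu+u\cdot\nabla u)+\nabla p=\mu_\lambda\Delta u,\qquad\dv u=0,\\
&C_A(\partial_t\theta+u\cdot\nabla\theta)=\kappa_\lambda\Delta\theta,\\
&u|_{t=0}=\varrho^{-1}\mathcal P\la v,\varphi_0\ra,\qquad\theta|_{t=0}=C_A^{-1}\la\zeta,\varphi_0\ra,
\end{aligned}\right.
\end{equation}
$\mathcal P$ is the Leray projection, and for all $t\ge0$,
\begin{equation}\label{energy}
\frac12\int(\varrho|u|^2+C_A\theta^2)(t)\,dx+\int_0^t\!\!\int(\mu_\lambda|\nabla u|^2+\kappa_\lambda|\nabla\theta|^2)\le\liminf_{\ep\to0}\frac{H(f_0^\ep)}{\ep^2}.
\end{equation}
\end{thm}

\begin{thm}\label{thm-crit}
Let $\lambda=0$, and let $u_0\in L^2(\T^3)$ be divergence free. Let $F^\ep$ be limit solutions whose data satisfy
\[
\iint f_0^\ep\,dxdv\to\varrho,\qquad\frac1\ep\int vf_0^\ep\,dv\to\varrho u_0\ \text{ in distributions},\qquad\frac{H(f_0^\ep)}{\ep^2}\to\frac\varrho2\|u_0\|_{L^2}^2 .
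\]
Then, along a subsequence, $\ep^{-1}\int vF^\ep(dv)\to\varrho u$ in distributions, where $u\in L^\infty_tL^2_x$, $\nabla u\in L^2_{t,x}$ and $\dv u=0$. For every smooth divergence free $U$ on $[0,T]\times\T^3$ and almost every $t\le T$,
\begin{equation}\label{diss}
\frac\varrho2\|(u-U)(t)\|_{L^2}^2+\int_0^t\!e^{c(t-s)}\!\!\int\big(\mu_0|\nabla(u-U)|^2+\mathcal N(U)\cdot(u-U)\big)dxds\le\frac\varrho2e^{ct}\|u_0-U(0)\|_{L^2}^2 .
\end{equation}
Here $\mathcal N(U)=\varrho(\partial_tU+U\cdot\nabla U)-\mu_0\Delta U$ and $c=C\|\nabla U\|_{L^\infty}$, with $C$ absolute.

In particular, if the Navier-Stokes equations with viscosity $\mu_0$ and datum $u_0$ have a smooth solution $U$ on $[0,T]$, then $u=U$ there. In that case the whole sequence $\ep^{-1}\int vF^\ep(dv)$ converges in total variation on $[0,T]\times\T^3$.
\end{thm}

\begin{rmk}
All square integrable fluid data are reached. In Theorem \ref{thm-Leray}, take $\varphi_0=u_0\cdot v+\theta_0\zeta$ with $\dv u_0=0$, and define $f_0^\ep$ by $f_0^\ep/(1+f_0^\ep)=m\exp(\ep\varphi_0\one_{|u_0|+|\theta_0|\le\ep^{-1/2}})$. Then \eqref{energy} is exactly Leray's inequality. In Theorem \ref{thm-crit}, take $f_0^\ep=M(v-\ep u_0(x))$. Both theorems also apply to classical solutions on their interval of existence, with no uniformity in $\ep$ of the pointwise bound.
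\end{rmk}

\begin{rmk}
We do not prove that $\nu$ is a Dirac mass or that $\mathfrak d=0$, so Theorem \ref{thm-ex} is weaker in form than the DiPerna-Lions theorem. The fluid limits are proved for limit solutions, and not for every object satisfying (i)--(iii). At $\lambda=0$ we obtain a dissipative solution, of the kind introduced by Lions \cite{Li2}, and do not claim that it is a Leray solution. Below the critical temperature Theorem \ref{thm-ex} applies, but we prove no fluid limit.
\end{rmk}

\subsection{Novelties of the results}
The main new idea concerns a highly occupied velocity $p$. We look only at the dissipation caused by collisions involving $p$, and show that it implies a Harnack inequality for $f$ on annuli centered at $p$, with a linear error. It follows that a particle at $p$ scatters the weakly occupied states at a rate $O(\la p\ra^{3/2})$, up to dissipation, however large the density is. This gives Theorem \ref{thm-est}.

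For $\lambda>0$ this bound leaves a conservation defect of order one in the fluid limit. We remove it by a rigidity argument: a gas in equilibrium with a condensate has zero chemical potential, so it can be close to $M$ only on a small set of velocities. For $\lambda=0$ the additional tool is a Hardy inequality for the linearized operator.

Other ingredients are borrowed. Capped occupation numbers are used in \cite{LiLu}. Measure-valued solutions go back to DiPerna \cite{DP}, renormalized solutions with defect measure are those of \cite{AV}, and control of the defect by dissipation appears in \cite{ASR}. Weak continuity of cubic collision terms is due to Lions \cite{Li}. The square root variables and truncated conservation laws follow \cite{BGL,GSR2}, the treatment of acoustic waves follows \cite{LM1}, and the modulated entropy follows \cite{LM2,SR}.

\subsection{Notations}
\begin{itemize}
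\item $\jv=(1+|v|^2)^{1/2}$, $s\wedge s'=\min(s,s')$, and $B_R=\{|v|\le R\}$.
\item For a density $g$ we write $y=1+g$, $z=g/(1+g)$ and $\sh=\int h(g)\,dv$. We abbreviate $D(g)$ to $D$.
\item $\|\phi\|^2=\la\phi,\phi\ra$, $\|\phi\|_*^2=\la\jv\phi,\phi\ra$ and $\mathcal E(\phi)=[\Sy\phi,\Sy\phi]$.
\item The collision invariants are the linear combinations of $1,v,|v|^2$. For $\lambda>0$, $\Pi$ is the orthogonal projection onto them in $L^2(N^2dv)$.
\item $\gamma\in C_c^\infty((-2,2);[0,1])$ is a fixed function equal to $1$ on $[-1,1]$.
\end{itemize}

\subsection{Organization of this paper}
Section \ref{s2} treats the truncated equation. Section \ref{s3} contains the estimates of the collision operator and proves Theorem \ref{thm-est}. Theorem \ref{thm-ex} is proved in Section \ref{s4}, and the two fluid limits in Section \ref{s5}. Two auxiliary lemmas are proved in the Appendix.

\section{Truncated Boltzmann-Bose-Einstein equation}\label{s2}

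\begin{lem}
For all $\lambda\ge0$ and $g\ge0$,
\begin{equation}\label{ent}
(\sqrt z-\sqrt m)^2\le h(g),\qquad\frac{(g-M)^2}{9(1+M)(g+M)}\le h(g),\qquad\ell g\le C(h(g)+\sqrt m).
\end{equation}
In particular $1+\ell g\le Ch(g)$ when $g\ge2M+1$.
\end{lem}

\begin{proof}
Since $dh/dz=y^2\log(z/m)$, we have $h\ge z\log(z/m)-z+m\ge(\sqrt z-\sqrt m)^2$. Next, $h=\int_M^g\frac{g-s}{s(1+s)}ds$. This is at least $(g-M)^2/(8N^2)$ if $g\le2M$. If $g\ge2M$, the range $s\le\frac32M$ gives $h\ge(g-M)/(9(1+M))$. The second bound follows, and it implies the third for $\ell\le1$. For $\ell\ge1$, nonnegativity of the relative entropy with $\ell/2$ in place of $\ell$ gives $\frac12\ell g\le h-\log(1-\sqrt m)$. Finally, $h\ge1/9$ when $g\ge2M+1$.
\end{proof}

The entropy adapted to \eqref{trunc} is
\[
h_n(f)=h(g)+(f-g)\big(\ell-\log(1+e^{|v|}/n)\big),\qquad g=f\wedge ne^{-|v|}.
\]
It satisfies $h_n'(f)=\log(z/m)$, and $h_n\le h$ by convexity. For $n\ge1$,
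\begin{equation}\label{slope}
\log(1+e^{|v|}/n)\le\tfrac14|v|^2\one_{|v|\ge5}+e^5/n .
\end{equation}

\begin{prop}\label{prop-tr}
Let $f_0\ge0$ and $\jv^2f_0\in L^1$. Then \eqref{trunc} has a unique mild solution $0\le f^n\in C([0,\infty);L^1)$. It conserves energy, satisfies the local conservation laws of mass and momentum, and obeys
\begin{equation}\label{Hthm}
\iint h_n(f^n(t))\,dxdv+\frac1{\ep^2}\int_0^t\!\!\int D(g^n)\,dxds\le H(f_0).
\end{equation}
A classical solution on $[0,T]$ coincides with $f^n$ there for all large $n$.
\end{prop}

\begin{proof}
Constants here depend on $n$ and $\ep$. If $0\le g,\tilde g\le ne^{-|v|}$, then $G+G'\le C\exp(-(|v_1|^2+|v_2|^2)^{1/2})$. The quartic terms in $G-G'$ cancel, and the symmetries of $d\Omega$ give, for all $R\ge1$,
\[
\|Q(g)-Q(\tilde g)\|_{L^1_{x,v}}\le C\|\jv(g-\tilde g)\|_{L^1_{x,v}}\le CR\|g-\tilde g\|_{L^1_{x,v}}+Ce^{-R/2}.
\]
So $f\mapsto Q(f_+\wedge ne^{-|v|})$ is bounded and log-Lipschitz on $L^1$. Osgood's theorem for differential equations in Banach spaces \cite[Section 3.1]{BCD}, applied along characteristics, gives a unique global solution, which depends continuously on $f_0$. It is nonnegative because $Q(g)\ge-C\jv g$. The conservation laws follow from \eqref{weak}, and the last assertion from uniqueness.

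For the datum $f_0+\delta e^{-|v|}$ we have $f\ge\delta e^{-C(1+t)\jv}$. We may then multiply the equation by $\log(z/m)$ and use \eqref{weak}. Since $h'\le\ell$, this gives \eqref{Hthm} with an additional $C\delta$ on the right. Let $\delta\to0$ and apply Fatou's lemma, noting that $h_n(f)+e^5f/n\ge0$.
\end{proof}

If $\psi=\partial_s\Theta$ is supported in $\{s<ne^{-|v|}\}$, the chain rule along characteristics gives
\begin{equation}\label{ren}
\mathsf T\big(\Theta(v,f^n)\big)=\ep^{-1}\psi(v,g^n)\,Q(g^n).
\end{equation}

We shall prove the fluid limits uniformly in the truncation.

\begin{thm}\label{thm-unif}
Theorems \ref{thm-Leray} and \ref{thm-crit} hold when $F^\ep$ is replaced by the solution of \eqref{trunc} with datum $f_0^\ep$ and any $n=n_\ep\ge\ep^{-3}$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm-Leray} and \ref{thm-crit}]
By the energy bound and Ascoli's theorem, we can choose $n_\ep\ge\ep^{-3}$ such that $|\int\jv\phi\,d(F^\ep-f^{n_\ep})|\le\ep^2\|\phi\|_{C^1}$ for all $\phi$ supported in $t\le1/\ep$. The two sequences then have the same scaled limits, and Theorem \ref{thm-unif} applies. The strong convergence in Theorem \ref{thm-unif} is uniform in $n\ge\ep^{-3}$, because $n_\ep$ is arbitrary. It passes to $F^\ep$ by lower semicontinuity of the total variation.
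\end{proof}

\section{Linear and nonlinear collision operators analysis}\label{s3}

\subsection{Coercivity estimate}
We recall the spectral gap of the classical hard sphere operator (see \cite[Section 2.3]{GSR2}). Put $E_*^2=|v_1|^2+|v_2|^2$. If $\phi$ is orthogonal to the collision invariants in $L^2(e^{-|v|^2/2}dv)$, then
\begin{equation}\label{gap}
\int e^{-E_*^2/2}(\Sy\phi)^2d\Omega\ge c\int\jv e^{-|v|^2/2}\phi^2dv,
\end{equation}
provided the right side is finite. For $\lambda>0$, $N^2$ is comparable to $m$. Therefore, as in \cite[Theorem 3.1]{HJZ},
\begin{equation}\label{gap2}
c_\lambda\|\phi-\Pi\phi\|_*^2\le\mathcal E(\phi)\le C_\lambda\|\phi\|_*^2 .
\end{equation}
For $\lambda=0$, let $\Pi_2$ be the projection onto spherical harmonics of degree two. It is a weighted average of rotations, so it is an orthogonal projection for each of the rotation invariant forms used here.

\begin{lem}\label{hardy}
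Let $\lambda=0$. Then $\mathcal E(\phi)\le C\|\phi\|_*^2$. If $\phi=\Pi_2\phi\in L^2(\jv m\,dv)$, then $\|\phi\|_*^2\le C\mathcal E(\phi)$.
\end{lem}

\begin{proof}
We have $N_1N_2N_3N_4=N_1^2M_2(1+M_3)(1+M_4)/(1+M_1)$, and $1+M$ is comparable to $1+|v|^{-2}$. By symmetry we may assume $|v_4|\ge|v_3|$, so that $1+M_4\le C(1+E_*^{-2})$. As $\sigma$ varies, $|v_3|^2$ is uniformly distributed on an interval $[s_-,s_+]$ with $s_-s_+=(v_1\cdot v_2)^2$ and $s_+\ge E_*^2/2$. The mean of $|v_3|^{-2}$ is thus at most $4s_-^{-1/4}s_+^{-3/4}\le CE_*^{-1}|v_1\cdot v_2|^{-1/2}$. Hence $\mathcal E(\phi)\le C\int kN^2\phi^2dv$, where
\[
k(v_1)=(1\wedge|v_1|^2)\int M_2(1+E_*^{-2})\big(E_*+|v_1\cdot v_2|^{-1/2}\big)dv_2\le C\la v_1\ra .
\]
For small $v_1$, the most singular term is bounded by $C|v_1|^{3/2}\int_0^\infty s^{-1/2}(|v_1|^2+s^2)^{-1}ds$, which is a constant.

A function $\phi=\Pi_2\phi$ is orthogonal to the invariants for every radial weight. Dilating \eqref{gap} gives
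\[
R^{-8}\int e^{-E_*^2/2R^2}(\Sy\phi)^2d\Omega\ge cR^{-4}\int\la v/R\ra e^{-|v|^2/2R^2}\phi^2dv .
\]
Sum over $R=2^{-j}$, $j\ge0$. The weight on the left is at most $C(1+E_*^{-8})e^{-E_*^2/2}\le CN_1N_2N_3N_4$. The weight on the right is at least $c\jv N^2$.
\end{proof}

The Lax-Milgram lemma now defines $\hat A$ for $\lambda>0$ and $\hat B=\Pi_2\hat B$ for $\lambda\ge0$, with finite norms $\|\cdot\|_*$. By rotation invariance,
\begin{equation}\label{iso}
\la\hat A_i,A_j\ra=\kappa_\lambda\delta_{ij},\qquad\la\hat B_{ij},B_{kl}\ra=\mu_\lambda\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big).
\end{equation}

\subsection{Some preliminary formulas}
In the rest of this section $g\in L^1(\R^3)$ is nonnegative, Borel and finite. A collision is a rectangle
\[
v_1=p,\qquad v_3=p+a,\qquad v_4=p+b,\qquad v_2=p+c,\qquad c=a+b,\quad a\perp b .
\]
Carleman's representation is $d\Omega=4\,dp\,d\tau$, where $d\tau=\delta(a\cdot b)\,da\,db$. We call $(a,b)$ a triangle. For fixed $a$, the vector $b$ runs over a plane, with density $1/|a|$. For fixed $c$, the vector $a$ runs over the sphere with diameter $[0,c]$, with density $1/|c|$. Write $a=\cos\alpha\,\mathsf R_{e,\alpha}c$, where $\mathsf R_{e,\alpha}$ is the rotation by $\alpha\in(0,\pi/2)$ about a unit vector $e\perp c$. Then
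\begin{equation}\label{tau}
d\tau=|c|\sin\alpha\cos\alpha\,dc\,de\,d\alpha .
\end{equation}
With $y_a=y(p+a)$, $y_p=y(p)$ and so on, put
\[
J=y_ay_by_c(\sqrt{z_pz_c}-\sqrt{z_az_b})^2,\qquad D_p=\int J\,d\tau,\qquad\text{so that}\qquad D(g)=4\int y_pD_p\,dp .
\]

\emph{Random splitting.} Let $(c,e)$ be a random pair with $e\perp c$ and $|e|=1$. Assume that its law is rotation invariant, and that $|c|$ has a bounded density with compact support in $(0,\infty)$. Let $\alpha$ be an independent angle, with a bounded density compactly supported in $(-\frac\pi2,\frac\pi2)\setminus\{0\}$. Split $c$ into $a=\cos\alpha\,\mathsf R_{e,\alpha}c$ and $b=c-a$. By \eqref{tau}, the law of $(a,b)$ is at most $C\one_{C^{-1}\le|c|\le C}\,\tau$. The pairs $(a,e)$ and $(b,e)$ are of the same kind as $(c,e)$, so the splitting can be repeated.

\begin{lem}\label{descent}
Let $\mathcal K$ be a compact subset of $\{(u,u')\in\R^6:0<|u'|<|u|\}$. There are $k$ and $C$ with the following property. If $L\ge1$ and the functions $F,\mathsf e\ge0$ satisfy $F(c)\le LF(a)+\mathsf e(a,b)$ on all triangles, then
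\[
\int_{\mathcal K}\big(F(u)-L^kF(u')\big)_+du\,du'\le CL^k\int_{C^{-1}\le|c|\le C}\mathsf e\,d\tau .
\]
\end{lem}

The proof is in the Appendix. A first consequence is the rigidity of a gas in contact with a condensate.

\begin{lem}\label{rigid}
Let $z_j:\R^3\to[0,1]$ satisfy $z_j(c)-z_j(a)z_j(b)\to0$ in $L^1_{loc}(d\tau)$. Then a subsequence converges in $L^1_{loc}$ to $e^{-\beta|v|^2}$, for some $\beta\in[0,\infty]$.
\end{lem}

\begin{proof}
By Lemma \ref{descent} with $L=1$, $(z_j(u)-z_j(u'))_+\to0$ in $L^1$ on bounded subsets of $\{|u'|<|u|\}$. Let $\Sigma_i=\{i\delta\le|v|<(i+1)\delta\}$. Pass to a subsequence along which the mean of $z_j$ on each $\Sigma_i$ has a limit $\bar z_i$. Then
\[
\limsup_j\int_{\Sigma_i}|z_j-\bar z_{i+1}|\,dv\le|\Sigma_i|(\bar z_i-\bar z_{i+1}).
\]
The sum over $i\le R/\delta$ is at most $CR^2\delta$. As $\delta$ is arbitrary, a subsequence converges in $L^1_{loc}$ to a function $Z(|v|^2)$ with $Z$ nonincreasing. It satisfies $Z(s+s')=Z(s)Z(s')$ almost everywhere, and its right-continuous version does so for all $s,s'>0$. Hence $Z(s)=e^{-\beta s}$.
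\end{proof}

\subsection{Harnack inequality and collision frequency}
In this subsection we fix $p$ and translate it to the origin. Let $Y=y\wedge y_0$ and $\xi=1/y=1-z$. We have $J\ge\frac14y_ay_by_c(z_0z_c-z_az_b)^2$ and
\[
\max(\xi_a,\xi_b)\le1-z_az_b\le\xi_a+\xi_b,\qquad\xi_c\le1-z_0z_c\le\xi_0+\xi_c .
\]
If $Y_c\ge4y_a$, then $z_0z_c-z_az_b\ge\xi_a/2$. Thus
\begin{equation}\label{cost}
Y_c\ge4y_a\quad\Longrightarrow\quad J\ge\frac{y_by_c}{16y_a}.
\end{equation}
If $y_a\wedge y_b\ge2(1+\delta)y_c$, then $z_az_b-z_0z_c\ge\delta\xi_c/(1+\delta)$, so $J\ge c_\delta(y_a\wedge y_b)$. Use this, and apply \eqref{cost} with $a,b$ ordered so that $y_a\le y_b$. We obtain, on every triangle,
\begin{equation}\label{updown}
Y_c\le4(Y_a\wedge Y_b)+16J,\qquad Y_a\wedge Y_b\le2(1+\delta)Y_c+C_\delta J .
\end{equation}
Below, $R$, $R'$, $R_0$ and $L\ge1$ are powers of $2$, and $\mathcal A_R=\{R\le|v|\le4R\}$.

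\begin{lem}\label{harnack}
There is an absolute constant $C_0$ such that, for all $R$ and $L$,
\[
\int_{\mathcal A_R}\int_{\mathcal A_{LR}}\big(Y(u)-C_0L^2Y(v)\big)_+dv\,du\le C_LR^2\int_{R/C_L\le|c|\le C_LR}J\,d\tau .
\]
\end{lem}

\begin{proof}
By dilation we may take $R=1$. Let $\mathcal W=\{\frac1{100}\le|u'|\le\frac12\}$. By \eqref{updown} and Lemma \ref{descent}, there is an absolute $k$ such that $\int_{\mathcal A_1\times\mathcal W}(Y(u)-4^kY(u'))_+$ obeys the stated bound.

Let $u$ and $v$ be independent and uniform in $\mathcal A_1$ and $\mathcal A_L$. Define $j$ by $2^j=256L^2$. Split $v$, and then each of its pieces, through $j$ generations, with angles uniform in $[\frac\pi4-\delta,\frac\pi4+\delta]$. Take $\delta=\delta(L)$ so small that $(1+\delta)^j\le2$ and all $2^j$ final pieces $u'_i$ lie in $\mathcal W$. The second inequality in \eqref{updown} gives $\min_iY(u_i')\le2^{j+1}Y(v)+C_L\sum J$, where the sum is over the triangles used. With $C_0=512\cdot4^k$,
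\[
\big(Y(u)-C_0L^2Y(v)\big)_+\le\sum_i\big(Y(u)-4^kY(u_i')\big)_++C_L\sum J .
\]
Each $u_i'$ has a bounded density and is independent of $u$. Taking expectations finishes the proof.
\end{proof}

Fix $L_0$ with $C_0L_0^2\le L_0^{9/4}$. Let $D_0(R)$ be the integral of $J$ over $R/C\le|c|\le CR$, where $C$ is the largest $C_L$ with $L\le L_0$. Then $\sum_RD_0(R)\le CD_0$. Let $\Lambda_R$ be a median of $Y$ on $\mathcal A_R$, and put $Y_R^+=(Y-C_0\Lambda_R)_+$ and $Y_R^-=(\Lambda_R-C_0Y)_+$. In Lemma \ref{harnack} we may restrict $u$, or $v$, or both, to one side of the median. For $L=1$ this gives
\begin{equation}\label{H1}
\int_{\mathcal A_R}(Y_R^++Y_R^-)\,dv\le CR^{-1}D_0(R).
\end{equation}
For $L\le L_0$ it gives $\Lambda_R\le C_0L^2\Lambda_{LR}+CR^{-4}D_0(R)$. Iterating, we get for $R\le R_0$
\begin{equation}\label{H2}
\Lambda_R\le C\Big(\frac{R_0}R\Big)^{9/4}\Lambda_{R_0}+C\sum_{R\le R'\le R_0}\Big(\frac{R'}R\Big)^{9/4}\frac{D_0(R')}{(R')^4}.
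\end{equation}

\begin{lem}\label{freq}
For each $K\ge1$ there are $K_*>K$ and $C$ with the following property. Let $g(0)\ge K_*$ and $0<r\le1$. Let $E\subset\{g\le K\}$ lie in a unit cube. Then
\[
\int\big(\one_E(a)+\one_E(c)\big)(g_b\wedge g_0)\Big(1\wedge\frac{|b|^2}{r^2}\Big)d\tau\le Cr^{-2}D_0+Cr^{-1/4}|E|^{2/3}\big(1+\operatorname{dist}(0,E)\big)^{3/2}.
\]
\end{lem}

\begin{proof}
Let $R_0\ge1$ be minimal with $E\subset B_{R_0}$, and put $I_E=\int_E|v|^{-1}dv\le C|E|^{2/3}/R_0$. It suffices to bound the integral by $C(r^{-2}D_0+r^{-1/4}R_0^{5/2}I_E)$. Any plane or sphere meets the cube in a set of bounded area. So for $F\ge0$,
\begin{equation}\label{marg}
\int\big(\one_E(a)+\one_E(c)\big)F(b)\,d\tau+\int\one_E(a)F(c)\,d\tau\le C\int\frac{F(v)}{|v|}dv .
\end{equation}
Set $K_0=4(1+K)$ and $K_1=2C_0^2K_0$, and take $K_*>K_1$.

\emph{Step 1: large $b$, highly occupied.} Let $a\in E$, $R\ge R_0$ and $R\le|b|<2R$, so that $b,c\in\mathcal A_R$. If $Y_c\ge K_0$, then $J\ge Y_b/4$ by \eqref{cost}. Otherwise $Y_b\le Y_R^+(b)+C_0Y_R^-(c)+K_1/2$. In both cases
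\[
Y_b\one_{Y_b\ge K_1}\le4J+2Y_R^+(b)+2C_0Y_R^-(c).
\]
Integrate, use \eqref{marg} and \eqref{H1}, and sum over $R$:
\begin{equation}\label{st1}
\int_{|b|\ge R_0}\one_E(a)\,Y_b\one_{Y_b\ge K_1}\,d\tau\le CD_0 .
\end{equation}
Now take $R=R_0$ and $\Lambda=\Lambda_{R_0}$. The corresponding triangles have measure $3\pi R_0^2I_E$. Suppose that $\Lambda\ge2C_0K_0R_0^{1/4}$. On each of these triangles, either $Y_R^-(b)+Y_R^-(c)\ge\Lambda/2$, or $Y_b,Y_c\ge\Lambda/(2C_0)$ and then $J\ge c\Lambda^2$ by \eqref{cost}. Hence $R_0^2I_E\le CD_0(\Lambda^{-2}+\Lambda^{-1}R_0^{-2})$, which gives $R_0^{9/4}\Lambda I_E\le CD_0$. So for every value of $\Lambda$,
\begin{equation}\label{hole}
R_0^{9/4}\Lambda_{R_0}I_E\le C(D_0+R_0^{5/2}I_E).
\end{equation}

\emph{Step 2: $|b|<2R_0$.} This range contains all triangles with $c\in E$. For $R\le R_0$, the triangles with $R\le|b|<2R$ and with $a$ or $c$ in $E$ have measure at most $CR^2I_E$. Use $Y_b\le Y_R^+(b)+C_0\Lambda_R$, \eqref{marg} and \eqref{H1}. These triangles contribute at most
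\[
Cr^{-2}D_0(R)+CI_E\Lambda_RR^2(1\wedge R^2/r^2).
\]
Insert \eqref{H2} and sum over $R$. Since $\sum_RR^{-1/4}(1\wedge R^2/r^2)\le Cr^{-1/4}$ and $\sum_{R\le R'}(R/R')^{7/4}\le C$, the total is at most $Cr^{-2}D_0+Cr^{-1/4}R_0^{9/4}\Lambda_{R_0}I_E$. Now apply \eqref{hole}.

\emph{Step 3: large $b$, weakly occupied.} It remains to treat $a\in E$, $|b|\ge2R_0$ and $Y_b<K_1$. There $g_b\le K_1z_b$. We split $b$ inside the plane $a^\perp$, into
\[
b'=\cos\alpha\,\mathsf R_{a/|a|,\alpha}b,\qquad b''=b-b',\qquad\alpha\in[\pi/6,\pi/3].
\]
Let $\bar z=\max(z_{b'},z_{b''})$ and $\beta=1+1/(2K_1)$. We have $\sqrt{z_0z_b}\le\bar z+\sqrt{J(b',b'')}$, so $z_b\le\beta\bar z^2+CJ(b',b'')$ if $K_*$ is large. Let $\Gamma(s)=se^{32K_1s}$. If $\bar z\le1-1/K_1$, then $1-\beta\bar z\ge1/(2K_1)$, and
\[
\Gamma(\beta\bar z^2)\le2\bar ze^{-16\bar z}\,\Gamma(\bar z)\le\Gamma(\bar z)/16 .
\]
As $\Gamma$ is increasing and Lipschitz on bounded intervals,
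\[
\Gamma(z_b)\le\tfrac1{16}\big(\Gamma(z_{b'})+\Gamma(z_{b''})\big)+C\one_{Y_{b'}\ge K_1}+C\one_{Y_{b''}\ge K_1}+CJ(b',b'').
\]
Put $\mathcal I(R)=\int_{|b|\ge R}\one_E(a)\Gamma(z_b)\,d\tau$, which is finite by \eqref{marg}. Integrate the last inequality over $a\in E$ and $|b|\ge2R_0$, and average in $\alpha$. The maps $b\mapsto b'$ and $b\mapsto b''$ are similarities of $a^\perp$ with ratio at least $1/2$. So the first term gives at most $\frac12\mathcal I(R_0)$, and the two indicators give at most $CD_0$ by \eqref{st1}.

For the last term write $a=se$ with $|e|=1$. Then $d\tau=|b|^{-1}s\,ds\,de\,db$, and $\int\one_E(se)s\,ds\le CR_0\le C|b|^2$. By \eqref{tau} this term is also at most $CD_0$. Therefore
\[
\mathcal I(2R_0)\le\tfrac12\mathcal I(R_0)+CD_0\le\tfrac12\mathcal I(2R_0)+CR_0^2I_E+CD_0,
\]
which completes the proof.
\end{proof}

\subsection{Non-linear operator estimate}
For a set $\mathcal C$ of collisions, put
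\[
D_{\mathcal C}=\int_{\mathcal C}(\sqrt G-\sqrt{G'})^2d\Omega,\qquad\mathcal R_{\mathcal C}=\int_{\mathcal C}(G\wedge G')(\Sy\psi)^2d\Omega .
\]
We omit $\mathcal C$ when it is the set of all collisions. The identity
\begin{equation}\label{sq}
|G-G'|=(\sqrt G-\sqrt{G'})^2+2\sqrt{G\wedge G'}\,|\sqrt G-\sqrt{G'}|
\end{equation}
gives
\begin{equation}\label{CS}
\int_{\mathcal C}|G-G'||\Sy\psi|\,d\Omega\le4\|\psi\|_{L^\infty}D_{\mathcal C}+2\sqrt{D_{\mathcal C}\mathcal R_{\mathcal C}}.
\end{equation}

\begin{prop}\label{hot}
Let $K,R\ge1$ and $0<r\le1$. Let $\psi\in C^1$ be supported in $\{|v|\le R,\ s\le Ke^{-|v|}\}$, with
\[
|\psi|+r|\nabla_v\psi|+r|s\partial_s\psi|\le\jv^3 .
\]
Put $E=\{v:\psi(v,g(v))\ne0\}$ and $\vartheta=\int_Ee^{-|v|/2}dv$. Then for all $K'\ge K_*(K)$,
\[
\mathcal R_{\{\max g_i\ge K'\}}\le C_K\int_{g(p)\ge K'}g(p)\big(R^6r^{-2}D_p+r^{-1/4}\vartheta^{2/3}\la p\ra^{3/2}\big)dp .
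\]
\end{prop}

\begin{proof}
By the symmetries of $d\Omega$ we may assume that $g_p$ is the largest of the four values and that $g_a\le g_b$. Then $\psi_p=0$. We may also assume $G\wedge G'>0$ and $\Sy\psi\ne0$. Let $X=-\log z\le1/g$ and $\Delta=X_p+X_c-X_a-X_b=\log(G'/G)$. Then
\begin{equation}\label{Del}
(G\wedge G')\Delta^2\le4(\sqrt G-\sqrt{G'})^2=4y_pJ .
\end{equation}
Let $\delta=\frac14\log(1+1/K)$, so that $X\ge4\delta$ on $E$. If $|\Delta|>\delta$, the integrand of $\mathcal R$ is at most $CR^6y_pJ$.

Suppose that $|\Delta|\le\delta$. As $X_p\le X_b\le X_a$, we have $X_a-\delta\le X_c\le2X_a+\delta$. One of the vertices lies in $E$, so $X_a,X_c\ge\delta/2$. Thus $g_a,g_c\le C$, and
\[
G\wedge G'\le Cy_p\min\big(g_ag_b,\ g_c(1+g_b)\big).
\]
We use $(\Sy\psi)^2\le2\psi_b^2+2(\psi_c-\psi_a)^2$. For $|b|>r$ we bound $\psi_c$ and $\psi_a$ separately. For $|b|\le r$ we use that $\psi$ is Lipschitz in $(v,X)$ and that $|X_c-X_a|\le g_b^{-1}+|\Delta|$. This gives
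\[
(\psi_c-\psi_a)^2\le C\la p+a\ra^6\big(\one_E(p+a)+\one_E(p+c)\big)\Big(1\wedge\frac{|b|^2+g_b^{-2}}{r^2}\Big)+\frac{CR^6}{r^2}\Delta^2 .
\]
Note that $g_b(1\wedge(rg_b)^{-2})\le1/r$. Define
\[
\omega(v)=\jv^6e^{-|v|}\one_E(v),\qquad W_b=(g_b\wedge g_p)(1\wedge|b|^2/r^2)+r^{-1}\one_{|b|\le r}.
\]
Since $g\le Ke^{-|v|}$ on $E$, the preceding bounds and \eqref{Del} yield, in all cases,
\[
(G\wedge G')(\Sy\psi)^2\le Cy_p\big(R^6r^{-2}J+(\omega_a+\omega_c)W_b+\omega_bW_a+\omega_c\big).
\]
Now integrate in $d\tau$. The last term gives at most $C\vartheta\la p\ra$. The terms containing $r^{-1}$ give at most $Cr\int\omega(v)|v-p|^{-1}dv\le C\vartheta^{2/3}$. For the others, cut $E$ into its intersections $E_k$ with the unit cubes centered at $k\in\mathbb Z^3$, and apply Lemma \ref{freq}. The sum over $k$ converges, because $\omega\le C\la k\ra^6e^{-|k|}$ on $E_k$, $|E_k|\le Ce^{|k|/2}\vartheta$, and $1+\operatorname{dist}(p,E_k)\le C\la k\ra\la p\ra$.
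\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-est}]
We prove a localized version. Normalize $\|\psi\|_{C^1}=1$. Then a multiple of $\psi$ satisfies the assumptions of Proposition \ref{hot} with $r=1$, for suitable $K,R$. For $K'\ge K_*$ and $L\ge0$, let
\[
\mathcal C=\mathcal C(K',L)=\{\max g_i\ge K'\}\cup\{\max|v_i|\ge L\}.
\]
If $\max g_i<K'$, then $G\psi_1^2\le C_{K'}g_2\one_{|v_1|\le R}$. Also $|v_i|\le|v_1|+|v_2|$ for all $i$. By symmetry and Proposition \ref{hot},
\begin{equation}\label{tail}
\mathcal R_{\mathcal C}\le CD_{\mathcal C}+C\int_{g\ge K'}\jv^{3/2}g\,dv+C_{K'}\int_{|v|\ge L-R}\jv g\,dv,
\end{equation}
with $C$ independent of $K'$ and $L$. Take $L=0$ and $K'=K_*$, and use \eqref{CS}.
\end{proof}

\section{A priori estimate and global existence}\label{s4}

We need the following variant of the averaging lemma of \cite{GLPS}. It is proved in the Appendix.

\begin{lem}\label{avg}
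Let $W$ be a compactly supported function on $\R\times\T^3\times B_R$, with $\|W\|_{L^2}\le1$ and $\|W\|_{L^\infty}\le1/\ep$. Suppose that for all smooth $\chi$,
\[
\Big|\iiint W\,\mathsf T\chi\Big|\le\|\chi\|_{L^2_{t,x}C^1(B_R)}+\ep\|\chi\|_{L^\infty_{t,x}C^1(B_R)}.
\]
Then $\|\int W\,dv\|_{L^2_tH^{1/20}_x}\le C_R$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
The first paragraph of the theorem follows from Proposition \ref{prop-tr}, since the energy bound gives tightness. Pass to a further subsequence so that $f^n$ and $(f_1^n,\dots,f_4^n)$ generate Young measures $\nu$ and $\pi$, and $D(g^n)$ converges weakly-$*$. The functions $g^n$ generate the same Young measures. Put $\mathfrak m=F-\overline f$ and $\mathfrak d=\lim D(g^n)-\overline{D(f)}$. Both are nonnegative by Fatou's lemma for Young measures.

(ii) Fix $K',L\ge5$. For large $n$, we have $h_n(f)\ge h(f\wedge K')+(f-K')_+(\ell-1/K')$ on $B_L$, and $h_n\ge0$ outside $B_L$. Integrate \eqref{Hthm} against a nonnegative function of $t$. Then let $n$, $K'$ and $L$ tend to infinity, in this order.

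(iii) By \eqref{ren} and \eqref{weak}, the left side of (iii), written for $f^n$, vanishes for large $n$. Insert in the collision term a continuous cutoff, compactly supported in the $v_i$ and $g_i$ and equal to one outside $\mathcal C(K',L)$. The part with the cutoff converges to its integral against $\pi$. The cutoff can then be removed, because $\overline{|G-G'||\Sy\psi|}$ is integrable by Theorem \ref{thm-est} and Fatou's lemma. By \eqref{CS} and \eqref{tail}, the remaining part is at most
\[
C\iint\|\psi(t,x)\|_{C^1}\Big(\delta^{-1}D_{\mathcal C}+\delta\int_{f^n\ge K'}\jv^{3/2}f^n\,dv\Big)dxdt+\frac{C_{K',\Theta}}L .
\]
Let $n$, $L$ and $K'$ tend to infinity, in this order. Then $D_{\mathcal C}\to\mathfrak d$. The inner integral tends to the $(t,x)$-marginal of $\jv^{3/2}\mathfrak m$, by the energy bound.

(i) Let $\chi\in C_c^\infty(\R^3)$ and $\beta\in C_c^\infty([0,\infty))$. By \eqref{ren} and Theorem \ref{thm-est}, Lemma \ref{avg} applies to a multiple of $\one_{[0,T]}\chi\beta(f^n)$. The same bounds show that each Fourier coefficient in $x$ of $\int\chi\beta(f^n)\,dv$ is bounded in $BV(0,T)$. So these averages are compact in $L^2_{t,x}$. Given $\beta^{(1)},\beta^{(2)},\beta^{(3)}$, we may therefore assume that $\beta^{(j)}(f^n(t,x,\cdot))\rightharpoonup\overline{\beta^{(j)}(f)}(t,x,\cdot)$ for almost every $(t,x)$.

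Any three vertices of a rectangle are a corner and its two neighbors, say $v_1,v_3,v_4$. Test $\beta^{(1)}(f_1^n)\beta^{(2)}(f_3^n)\beta^{(3)}(f_4^n)$ against $\chi'(v_1,v_3)\chi(v_4)\,d\Omega$, with $\chi'$ compactly supported in $\{v_1\ne v_3\}$. The integral in $v_4$ is $4|a|^{-1}$ times the Radon transform of $\chi\beta^{(3)}(f^n)$ on the plane $v_1+a^\perp$. The Radon transform is compact from $L^2(B_R)$ to $L^2(\mathbb S^2\times\R)$ \cite[Section II.5]{Na}. So this integral converges strongly in $L^2_{loc}(dv_1dv_3)$. The tensor product $\beta^{(1)}(f_1^n)\beta^{(2)}(f_3^n)$ converges weakly to the product of the limits. This proves the product structure. Finally, $G-G'=f_1f_2(1+f_3+f_4)-f_3f_4(1+f_1+f_2)$ contains only products of at most three distinct factors.
\end{proof}

\section{Hydrodynamic limits}\label{s5}

This section proves Theorem \ref{thm-unif}. We write $f,g$ for $f^{n_\ep},g^{n_\ep}$, work on an arbitrary interval $[0,T]$, and extract subsequences as needed.

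\subsection{Fluctuations and dissipation}
Here $\lambda\ge0$. The total mass is bounded, by \eqref{ent} if $\lambda>0$ and by assumption if $\lambda=0$. So \eqref{Hthm} and \eqref{slope} give
\begin{equation}\label{bounds}
\sup_t\Big(\int\sh\,dx+\iint\ell\,(f-g)\,dxdv\Big)\le C\ep^2,\qquad\iint D\,dxdt\le C\ep^4 .
\end{equation}
Moreover $f,g\to M$ in $L^\infty_tL^1_{x,v}$. For $\lambda>0$ this follows from \eqref{ent} and \eqref{bounds}. For $\lambda=0$, \eqref{ent} gives $(M-g)_+\to0$, and we use that the total mass tends to $\varrho$. Put
\[
w=2\big(\sqrt{z/m}-1\big),\qquad q^\ep=\frac2{\ep^2}\frac{\sqrt{z_1z_2}-\sqrt{z_3z_4}}{\sqrt{m_1m_2}},
\]
so that
\begin{equation}\label{wq}
\ep^2q^\ep=\Sy w+\tfrac12(w_1w_2-w_3w_4).
\end{equation}
By \eqref{ent} and \eqref{bounds}, $w/\ep\rightharpoonup\varphi$ in $L^\infty_tL^2(m\,dvdx)$ and $q^\ep\rightharpoonup q$ in $L^2(m_1m_2\,d\Omega dxdt)$. By \eqref{wq}, $\Sy\varphi=0$. So $\varphi$ is a collision invariant, and we denote its odd part by $u\cdot v$. Since $g\to M$ in measure, the bounded sequence $2\ep^{-2}(\sqrt G-\sqrt{G'})$ converges weakly in $L^2(d\Omega dxdt)$ to $q(N_1N_2N_3N_4)^{1/2}$. Hence
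\begin{equation}\label{qq}
\int_0^t\!\!\int[q,q]\,dxds\le\liminf\ep^{-4}\int_0^t\!\!\int D\,dxds .
\end{equation}

\begin{lem}\label{transport}
For all $\chi\in C_c^\infty(\R^3\setminus\{0\})$, we have $\dv_x\la v\chi,\varphi\ra=-[q,\Sy\chi]$.
\end{lem}

\begin{proof}
Apply \eqref{ren} to $\Theta=\chi(v)(\beta(s)-M)$. Here $\beta$ is smooth, constant for large $s$, and $\beta(s)=s$ for $s\le1+\max_{\operatorname{supp}\chi}M$. Then $\Theta(v,g)=\chi N^2w+O(|\chi|w^2)$, so $\ep^{-1}\int\mathsf T\Theta\,dv\to\dv\la v\chi,\varphi\ra$. By \eqref{weak} and \eqref{sq}, this quantity equals
\[
-\frac14\int2\ep^{-2}(\sqrt G-\sqrt{G'})\,\sqrt{G\wedge G'}\,\Sy\psi\,d\Omega+O(\ep^{-2}D).
\]
The factor $\sqrt{G\wedge G'}\,\Sy\psi$ converges locally in measure to $(N_1N_2N_3N_4)^{1/2}\Sy\chi$, and is bounded outside $\mathcal C(K',L)$. By \eqref{tail} and the $L^1$ convergence of $g$, its $L^2$ norm on $\mathcal C(K',L)$ tends to zero as $\ep\to0$, $L\to\infty$ and $K'\to\infty$, in this order. So it converges strongly in $L^2$, and the lemma follows.
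\end{proof}

We will show in both cases that $\dv u=0$. Now $C_c^\infty(\R^3\setminus\{0\})$ is dense for the norm $\|\cdot\|_*$. Let $\chi=\Pi_2\chi$ tend to $\hat B_{ij}$, and use \eqref{gap2} or Lemma \ref{hardy}. By parity and \eqref{iso},
\begin{equation}\label{newton}
[q,\Sy\hat B]=-\mu_\lambda(\nabla u+\nabla u^{\mathsf t}).
\end{equation}
In particular $\nabla u\in L^2_{t,x}$.

\subsection{The limit above the critical temperature}
Let $\lambda>0$. Constants may now depend on $\lambda$. By \eqref{ent}, $\|w\|^2\le C\sh$ and $\int\jv^2g\,dv\le C(1+\sh)$.

\emph{Step 1: regularity in $x$.} Let $\Theta(v,s)$ be smooth and compactly supported in $v$, with $\partial_s\Theta$ compactly supported and $\Theta(v,M)=0$. Then $W=\ep^{-1}\Theta(v,f)$ is bounded in $L^\infty_tL^2_{x,v}$, and $|W|\le C/\ep$. By \eqref{ren} and Theorem \ref{thm-est},
\[
\Big|\int\chi\,\mathsf TW\,dv\Big|\le C\|\chi\|_{C^1_v}\,\ep^{-2}\big(\sqrt D+\sqrt{D\sh}+D\big).
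\]
The factor $\ep^{-2}\sqrt D$ is bounded in $L^2_{t,x}$, and the other two are $O(\ep)$ in $L^1_{t,x}$. The boundary terms at $t=0,T$ also carry a factor $\ep$. Lemma \ref{avg} shows that
\begin{equation}\label{reg}
\ep^{-1}\int\Theta(v,f)\,dv\quad\text{is bounded in }L^2(0,T;H^{1/20}_x).
\end{equation}

\emph{Step 2: the good set.} Take $\Theta=\gamma(|v|/R)(\beta(s)-M)^2$, where $\beta$ is smooth, nondecreasing, constant for large $s$, and equal to $s$ for $s\le1+\max M$. The function in \eqref{reg} is at most $C_R\sh/\ep$. It tends to zero in $L^\infty_tL^1_x$, and hence in $L^2_{t,x}$ by \eqref{reg}. Since $\Theta\ge c_Rw^2$ on $B_R$, the set of $(t,x)$ where $\|w\one_{B_R}\|>\delta$ has measure $o(\ep^2)$.

On the other hand, $\|w\one_{|v|>R}\|^2\le CR^{-2}(1+\sh)$. For large $R$, this exceeds $\delta^2$ on a set of measure at most $C\ep^2/(\delta R)^2$. Hence there is $\delta_\ep\to0$ such that
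\[
\mathcal G=\{(t,x):\|w\|\le\delta_\ep\}\quad\text{has a complement of measure }o(\ep^2).
\]
Write $w^0=\Pi w$ and $w^\perp=w-w^0$, so that $|w^0|\le C\jv^2\|w\|$. By \eqref{gap2} and \eqref{wq}, $\|w^\perp\|_*\le C\sqrt D+C\|w\|\|w\|_*$. All norms are finite, so on $\mathcal G$ we can absorb part of the last term:
\begin{equation}\label{relax}
\|w^\perp\|_*\le C(\sqrt D+\|w\|^2).
\end{equation}
It follows from \eqref{bounds} that
\begin{equation}\label{negl}
\mathsf n:=\|w\|^3+\|w^\perp\|_*^{3/2}+\|w^\perp\|_*^2+\ep^3=o(\ep^2)\quad\text{in }L^1(\mathcal G).
\end{equation}

\emph{Step 3: conservation defects.} Fix $0<\eta<\min(1,\lambda/4)$, and put
\[
\Phi(v,s)=\int_M^s\gamma\Big(\frac1\eta\log\frac{s'}{(1+s')m}\Big)ds',\qquad\Psi=\gamma(\ep^{1/6}|v|)\,\frac{\Phi(v,f)}{N^2}.
\]
Then $|\Psi|\le C(1\wedge|w|)$. For a collision invariant $\phi$, \eqref{ren} gives
\begin{equation}\label{cons}
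\ep^{-1}\partial_t\la\phi,\Psi\ra+\ep^{-2}\dv\la v\phi,\Psi\ra=\mathbf D(\phi):=\ep^{-3}\int Q(g)\psi\,dv,\qquad\psi=\phi\,\gamma(\ep^{1/6}|v|)\,\partial_s\Phi .
\end{equation}
We claim that, with $C$ independent of $\eta$,
\begin{equation}\label{defect}
\limsup_{\ep\to0}\|\mathbf D(\phi)\|_{L^1_{t,x}}\le C\eta^{1/24}.
\end{equation}
By \eqref{CS} and \eqref{bounds}, it suffices to prove that $\|\mathcal R\|_{L^1_{t,x}}\le C\eta^{1/12}\ep^2+o(\ep^2)$.

Proposition \ref{hot} applies to a multiple of $\psi$, with $r=\eta$, $R=2\ep^{-1/6}$ and $K=K(\lambda)$. We first show that there are $K'$ and $c_\eta>0$, depending on $\eta$, such that
\begin{equation}\label{thin}
|p|\le1/\eta,\quad g(p)\ge K',\quad D_p\le c_\eta\qquad\Longrightarrow\qquad\vartheta\le C\eta^{1/2}.
\end{equation}
Indeed, take any sequence of densities $g_j$ and points $p_j\to p$ with $g_j(p_j)\to\infty$ and $D_{p_j}\to0$. By Lemma \ref{rigid}, a subsequence satisfies $z_j\to e^{-\beta|v-p|^2}$ almost everywhere. As $E\subset\{|\log(z/m)|\le2\eta\}$, we get $\vartheta_j\to0$ if $\beta=\infty$. Otherwise
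\[
\limsup\vartheta_j\le\int_{|\mathsf p|\le2\eta}e^{-|v|/2}dv,\qquad\mathsf p(v)=(\beta-\tfrac12)|v|^2-2\beta p\cdot v+\beta|p|^2-\lambda .
\]
If $|\beta-\frac12|\le\frac14$ and $|2\beta p|\le\frac12\sqrt\lambda$, then $\beta|p|^2\le\lambda/4$. So one coefficient of $\mathsf p$ always has modulus at least $c_\lambda>0$. The Carbery-Wright inequality \cite{CW} states that $\mathbb P(|\mathsf p|\le s)\le C(s/\|\mathsf p\|_{L^2(\mathbb P)})^{1/2}$ for a quadratic polynomial and a log-concave probability $\mathbb P$. It bounds the last integral by $C_\lambda\eta^{1/2}$. So no sequence can violate \eqref{thin} with $C=2C_\lambda$.

For $|p|>1/\eta$ we have $\eta^{-1/4}\la p\ra^{3/2}\le\eta^{1/4}\la p\ra^2$. Together with \eqref{thin}, this gives
\[
\eta^{-1/4}\vartheta^{2/3}\la p\ra^{3/2}\le C_\eta D_p+C\eta^{1/12}\la p\ra^2\quad\text{whenever }g(p)\ge K'.
\]
We may take $K'\ge\max(K_*,1+2\max M)$. Then Proposition \ref{hot} and \eqref{ent} give
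\[
\mathcal R_{\{\max g_i\ge K'\}}\le C_\eta\ep^{-1}D+C\eta^{1/12}\sh,
\]
which is acceptable. For the remaining collisions, by symmetry,
\[
\mathcal R':=\mathcal R_{\{\max g_i<K'\}}\le C_\eta\int\la v_1\ra^4m_1z_2\one_{\Sy\psi\ne0}\,d\Omega .
\]
Outside $\mathcal G$ we use $\mathcal R'\le C_\eta\int\jv z\,dv\le C_\eta(L^4+\sh/L)$, valid for every $L\ge1$. The integral of $\mathcal R'$ over the complement of $\mathcal G$ is therefore $o(\ep^2)$.

On $\mathcal G$, note that $\Sy\psi\ne0$ forces some $v_j$ to lie in $O=\{|\log(z/m)|>\eta\}\cup\{|v|>\ep^{-1/6}\}$. If $v_2\notin O$, then $z_2\le Cm_2$. Using $m_1m_2=m_3m_4$, we get
\[
\mathcal R'\le C_\eta\int_O\big(\jv z+\jv^5m\big)dv\le C_\eta\Big(\|w^\perp\|_*^2+\int_O\jv^5m\,dv\Big).
\]
On the first set in $O$ we have $1\le C_\eta(|w^0|^3+|w^\perp|^{3/2})$. So $\mathcal R'\le C_\eta\mathsf n$ by H\"older's inequality, and \eqref{defect} follows from \eqref{negl}.

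\emph{Step 4: fluxes.} Constants may now depend on $\eta$. Regard $\Phi/N^2$ as a function of $w$, extended by constants to all of $\R$. Its derivatives up to order three are bounded uniformly in $v$, and its expansion at zero is $w+(\frac14+M)w^2+O(|w|^3)$. Its first derivative is $1+O(1\wedge|w|)$. Therefore
\begin{equation}\label{taylor}
\Phi/N^2=w^0+O(|w^0|^2+|w^\perp|),\qquad\Phi/N^2=w+(\tfrac14+M)(w^0)^2+O(|w^0|^3+|w^\perp|^{3/2}).
\end{equation}
Let $\varphi^\ep=\ep^{-1}\Pi\Psi$, which is bounded in $L^\infty_tL^2(N^2dvdx)$. Use the first expansion and \eqref{relax} on $\mathcal G$, and $|\Psi|\le C$ elsewhere. We find
\begin{equation}\label{close}
\varphi^\ep-\ep^{-1}\Psi\to0,\qquad\varphi^\ep-\ep^{-1}\one_{\mathcal G}w^0\to0\qquad\text{in }L^2(N^2dvdxdt).
\end{equation}
In particular $\varphi^\ep\rightharpoonup\varphi$. A collision invariant is determined by its pairings with five functions $\chi\in C_c^\infty(\R^3)$. So \eqref{reg} with $\Theta=\chi\Phi$ shows that
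\begin{equation}\label{xcomp}
\varphi^\ep=O(1)_{L^2_tH^{1/20}_x}+o(1)_{L^2_{t,x}}.
\end{equation}
By convexity of $h$, $|g-M|\le Ch(g)$ where $|\log(z/m)|>\eta$. Hence $|g-M-\Phi|\le Ch(g)$. By \eqref{bounds}, $\ep^{-1}(f-M)\to N^2\varphi$ in distributions, and $\varphi^\ep|_{t=0}\rightharpoonup\Pi\varphi_0$.

Let $Z=A$ or $B$. Since $w^0$ is an invariant, $w_1^0w_2^0-w_3^0w_4^0=-\frac12\Sy((w^0)^2)$. So \eqref{wq} gives, on $\mathcal G$,
\[
\la Z,w\ra=[\Sy\hat Z,\Sy w]=\ep^2[q^\ep,\Sy\hat Z]+\tfrac14\la Z,(w^0)^2\ra+O(\|w^\perp\|_*\|w\|_*).
\]
The error is $O(\mathsf n)$. Combining this with \eqref{taylor} and \eqref{close},
\[
\mathbf F_Z:=\ep^{-2}\la Z,\Psi\ra=[q^\ep,\Sy\hat Z]+\la Z,(\tfrac12+M)(\varphi^\ep)^2\ra+o(1)_{L^1_{t,x}}.
\]
Define $\varrho u^\ep=\la v,\varphi^\ep\ra$, $C_A\theta^\ep=\la\zeta,\varphi^\ep\ra$ and $3\varrho P^\ep=\la|v|^2,\varphi^\ep\ra$. We have $\nabla M=-vN^2$ and $\nabla N^2=-v(1+2M)N^2$. Integrating by parts in $v$,
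\begin{align*}
\mathbf F_B&=[q^\ep,\Sy\hat B]+\varrho\big(u^\ep\otimes u^\ep-\tfrac13|u^\ep|^2I\big)+o(1)_{L^1},\\
\mathbf F_A&=[q^\ep,\Sy\hat A]+(C_A\theta^\ep+\varrho P^\ep)u^\ep+o(1)_{L^1}.
\end{align*}

\emph{Step 5: passage to the limit.} With $c_s^2=\frac23K_A$, the equations \eqref{cons} read
\begin{gather*}
\varrho(\partial_tu^\ep+\ep^{-1}\nabla P^\ep)+\dv\mathbf F_B=\mathbf D(v),\qquad C_A\partial_t\theta^\ep+\dv\mathbf F_A=\mathbf D(\zeta),\\
3\varrho(\partial_tP^\ep+\ep^{-1}c_s^2\dv u^\ep)+2\dv\mathbf F_A=\mathbf D(|v|^2).
\end{gather*}
The weak limits $u,\theta,P$ are the moments of $\varphi$, so they do not depend on $\eta$. Multiplying by $\ep$ gives $\dv u=0$ and $\nabla P=0$. Integrating the last equation in $x$, and using \eqref{defect} and the assumption on $\varphi_0$, gives $|P|\le C\eta^{1/24}$. So $P=0$ and $\varphi=u\cdot v+\theta\zeta$. Lemma \ref{transport} now also gives $[q,\Sy\hat A]=-\kappa_\lambda\nabla\theta$.

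The Fourier coefficients of $\mathcal Pu^\ep$ and $\theta^\ep$ are bounded in $BV(0,T)$. By \eqref{xcomp}, $\mathcal Pu^\ep\to u$ and $\theta^\ep\to\theta$ strongly in $L^2_{t,x}$. Let $V=u^\ep-\mathcal Pu^\ep$. The only products that remain are $\mathcal P\dv(V\otimes V)$ and $\dv(P^\ep V)$. By \eqref{xcomp}, we may replace $V$ and $P^\ep$ by their projections onto finitely many Fourier modes, at the cost of an arbitrarily small error. Since $V$ is a gradient, the equations then give, up to $O(\ep)$ in $L^1$,
\[
c_s^2\,\mathcal P\dv(V\otimes V)=-\ep\partial_t\mathcal P(P^\ep V),\qquad\dv(P^\ep V)=-\tfrac\ep2\partial_t\big(c_s^{-2}(P^\ep)^2+|V|^2\big).
\]
Both right-hand sides tend to zero against smooth test functions. With \eqref{newton}, this shows that $(u,\theta)$ satisfies the weak form of \eqref{NSF}, including the initial conditions, up to an error $O(\eta^{1/24})$. Let $\eta\to0$.

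It remains to prove \eqref{energy}. Where $|w|\le\delta$ we have $h\ge(\frac12-C\delta)N^2w^2$, and $\ep^{-1}w\one_{|w|\le\delta}\rightharpoonup\varphi$. Also $\|\varphi\|^2=\varrho|u|^2+C_A\theta^2$. For $\phi=\hat B:\nabla u+\hat A\cdot\nabla\theta$ we have shown that $[q,\Sy\phi]=-\mathcal E(\phi)$. Therefore
\begin{equation}\label{bessel}
\int[q,q]\,dx\ge\int\mathcal E(\phi)\,dx=\int(\mu_\lambda|\nabla u|^2+\kappa_\lambda|\nabla\theta|^2)\,dx .
\end{equation}
Now \eqref{Hthm}, \eqref{slope} and \eqref{qq} give \eqref{energy} for almost every $t$. It holds for all $t$ by weak continuity. This completes the case $\lambda>0$. \qed

\subsection{The limit at the critical temperature}
Let $\lambda=0$, and put $\rho=\int f\,dv$ and $j=\ep^{-1}\int vf\,dv$. We know that $\rho\to\varrho$ in $L^\infty_tL^1_x$.

We first show that $j$ is bounded in $L^\infty_tL^1_x$ and tends to $\varrho u$ in distributions. By \eqref{bounds} and the Cauchy-Schwarz inequality, the contribution of $f-g$ tends to zero. On $\{r\le|v|\le1/r\}$ we have $g-M=N^2w+O(h)$. On the complement $\Sigma_r$, \eqref{ent} and $|v|^2(1+M)\le C\jv^2$ give
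\[
\frac1\ep\iint_{\Sigma_r}|v||g-M|\,dvdx\le C\Big(\iint_{\Sigma_r}\jv^2(g+M)\,dvdx\Big)^{1/2}.
\]
The right side tends to zero as $\ep\to0$ and then $r\to0$, by \eqref{ent} and the $L^1$ convergence of $g$. This proves the claim.

The continuity equation now gives $\dv u=0$. So \eqref{newton} holds, and so does \eqref{bessel} without the terms in $\theta$. The remaining task is to identify the stress.

\begin{lem}\label{stress}
Let $\lambda=0$. Let $g=g^\ep(t,x,v)$ be any densities with $\iint\sh\le C\ep^2$, $\iint D\le C\ep^4$ and $q^\ep\rightharpoonup q$. There are $\Sigma^\ep\rightharpoonup[q,\Sy\hat B]$, weakly in $L^1_{t,x}$, such that
\[
\Big|\ep^{-2}\int Bg\,dv-\Sigma^\ep\Big|\le C\ep^{-2}\sh,
\]
with $C$ absolute.
\end{lem}

\begin{proof}
We call a term admissible if it is bounded by $C\sh+o(\ep^2)_{L^1}$. Let $\mathcal G=\{\sh\le\delta\}$, with $\delta$ a small absolute constant. Outside $\mathcal G$, $\int|v|^2g\,dv$ is admissible by \eqref{ent}. We now work on $\mathcal G$.

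Since $\|\sqrt z-\sqrt m\|_{L^2}^2\le\sh$, the implicit function theorem provides $\ell'=\alpha+\frac\beta2|v-\mathsf u|^2$ and $m'=e^{-\ell'}$ with the following properties. The function $\varsigma=\sqrt z-\sqrt{m'}$ is orthogonal in $L^2(dv)$ to $\sqrt{m'}$ times every invariant, and
\[
\|\varsigma\|_{L^2}+|\alpha|+|\beta-1|+|\mathsf u|\le C\sqrt\sh .
\]
Note that $\alpha$ may be negative. We have
\begin{equation}\label{sig}
\sqrt{z_1z_2}-\sqrt{z_3z_4}=\sqrt{m_1'm_2'}\,\Sy(\varsigma/\sqrt{m'})+\varsigma_1\varsigma_2-\varsigma_3\varsigma_4 .
\end{equation}
Apply \eqref{gap}, translated and dilated, and absorb the quadratic terms as in \eqref{relax}. This gives $\int\jv\varsigma^2dv\le CD$. Next,
\[
\sqrt{m_2'}\,|\varsigma_1|\le|\sqrt{z_1z_2}-\sqrt{z_3z_4}|+C(|\varsigma_2|+|\varsigma_3|+|\varsigma_4|).
\]
Square this and integrate over triangles with $1\le|a|,|b|\le2$. We get $\varsigma(p)^2\le C(D_p+D)$ for $|p|\le1$. Let $\mathcal S=\{g>2M+1\}$ and $\tilde g=g\one_{\mathcal S^c}$. Since $\int gD_p\,dp\le D$ and $\int_{B_1}\tilde g\,dv\le C$, we obtain the first of the bounds
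\begin{equation}\label{wsig}
\int\jv(1+\tilde g)\varsigma^2dv\le CD,\qquad\int_{\mathcal S}(1+|v|^2g)\,dv\le C\sh .
\end{equation}
The second follows from \eqref{ent}.

Let $r_0=\max(|\mathsf u|,2\sqrt{\alpha_-/\beta})\le C\sh^{1/4}$, and let $\mathcal O=\{|v-\mathsf u|>r_0\}$. By \eqref{ent},
\[
\int_{\mathcal O^c}|v|^2g\,dv\le C(\sh+r_0^3)\le C\big(\sh+|\{\ell'\le0\}|\big).
\]
Where $\ell'\le0$ we have $|\varsigma|\ge1-\sqrt z\ge1/(2y)$. Also $\int_{\mathcal O^c}(1+\tilde g)\,dv\le Cr_0$. By \eqref{wsig} and the Cauchy-Schwarz inequality, $|\{\ell'\le0\}|\le C\sh+C\sqrt{Dr_0}$. So the contribution of $\mathcal O^c$ is admissible.

On $\mathcal O$ we have $\ell'\ge\frac\beta4|v-\mathsf u|^2$ and $|v|\le2|v-\mathsf u|$. So $M'=m'/(1-m')$ satisfies $|B|(1+M')\le C\jv^2$. By radial symmetry about $\mathsf u$, $\int_{\mathcal O}BM'dv=B(\mathsf u)\int_{\mathcal O}M'dv=O(\sh)$. The integrals of $Bg$ and $BM'$ over $\mathcal O\cap\mathcal S$ are admissible by \eqref{wsig}. On $\mathcal O\setminus\mathcal S$,
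\[
g-M'=(1+\tilde g)(1+M')\big(2\sqrt{m'}\,\varsigma+\varsigma^2\big).
\]
The term in $\varsigma^2$ contributes at most $C\ep^{-1}D+C\sh+O(\ep^3)$. To see this, use \eqref{wsig} for $|v|\le\ep^{-1/2}$ and \eqref{ent} for larger $|v|$. Up to admissible terms, $\int Bg\,dv$ therefore equals $\ep^2\int k^\ep Z^\ep dv$, where
\[
k^\ep=\one_{\mathcal G}\one_{\mathcal O\setminus\mathcal S}\,B(1+M')\sqrt{m'(1+\tilde g)},\qquad Z^\ep=2\ep^{-2}\one_{\mathcal G}\sqrt{1+\tilde g}\,\varsigma .
\]
By dominated convergence, $k^\ep\to B(1+M)\sqrt M$ in $L^2_{t,x,v}$. By \eqref{wsig}, $Z^\ep$ is bounded in $L^2(\jv dvdxdt)$. Write any weak limit as $\sqrt M\varphi'$. Then $\int k^\ep Z^\ep dv\rightharpoonup\int BN^2\varphi'dv$, and \eqref{sig} gives $q=\Sy\varphi'$. For almost every $(t,x)$ we have $[q,q]<\infty$, so $\|\Pi_2\varphi'\|_*<\infty$ by Lemma \ref{hardy}. Hence
\[
\int BN^2\varphi'dv=\la B,\Pi_2\varphi'\ra=[\Sy\hat B,\Sy\Pi_2\varphi']=[\Sy\hat B,q].
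\]
This does not depend on the choice of $\varphi'$, and the lemma follows.
\end{proof}

Let $U$ be smooth and divergence free, and put $g^U(v)=g(v+\ep U)$. Define
\[
\mathcal H_U(t)=\ep^{-2}\iint\big(h_n(f)+e^5f/n\big)dxdv-\int j\cdot U\,dx+\frac12\int\rho|U|^2dx .
\]
This is bounded uniformly in $t$ and $\ep$. By \eqref{slope}, for small $\ep$,
\begin{equation}\label{mod}
\mathcal H_U\ge\ep^{-2}\iint\Big(h(g^U)+\frac18|v-\ep U|^2(f-g)\Big)dxdv\ge0 .
\end{equation}
Combine \eqref{Hthm}, the local conservation of mass and momentum, and the assumptions on the data. We obtain
\begin{multline*}
\mathcal H_U(t)+\ep^{-4}\int_0^t\!\!\int D\le\frac\varrho2\|u_0-U(0)\|_{L^2}^2+o(1)\\
-\int_0^t\!\!\int\Big((j-\rho U)\cdot(\partial_tU+U\cdot\nabla U)+\ep^{-2}\nabla U:\int B(v-\ep U)f\,dv\Big).
\end{multline*}
Translation by $\ep U$ changes neither $D$ nor the weak limit $q$. So Lemma \ref{stress} applies to $g^U$. By \eqref{mod}, its error and the stress of $f-g$ are both bounded by $C\mathcal H_U$ in $L^1_x$. Let $\overline{\mathcal H}_U=\limsup_{\ep\to0}\mathcal H_U$. Using \eqref{qq}, \eqref{bessel} and \eqref{newton}, we find
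\[
\overline{\mathcal H}_U(t)+\int_0^t\!\!\int\big(\mu_0|\nabla(u-U)|^2+\mathcal N(U)\cdot(u-U)\big)\le\frac\varrho2\|u_0-U(0)\|_{L^2}^2+c\int_0^t\overline{\mathcal H}_U\,ds .
\]
For any smooth $U'$, we have $\mathcal H_{U'}\ge0$ and therefore
\[
\mathcal H_U\ge\int\Big(j\cdot(U'-U)-\frac\rho2(|U'|^2-|U|^2)\Big)dx .
\]
Integrate against a nonnegative function of $t$, let $\ep\to0$, and then let $U'\to u$ in $L^2$. This gives $\overline{\mathcal H}_U\ge\frac\varrho2\|u-U\|_{L^2}^2$ for almost every $t$. Gr\"onwall's lemma now yields \eqref{diss}.

If $U$ solves the Navier-Stokes equations with datum $u_0$, then $\mathcal N(U)$ is a gradient, and so $\overline{\mathcal H}_U=0$. Nonnegativity of the relative entropy for all translates of $g^U$ gives $|\int vg^Udv|^2\le2\rho\int h(g^U)\,dv$. With \eqref{mod}, $\|j-\rho U\|_{L^1_x}^2\le C\mathcal H_U$. Hence $j\to\varrho U$ in $L^1_{t,x}$. The limit does not depend on the subsequence, so the whole sequence converges. This completes the proof of Theorem \ref{thm-unif}. \qed

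\section{Appendix}

The geometric fact behind Lemma \ref{descent} is that any shorter vector can be reached from a given one by finitely many orthogonal projections. It is a form of Piron's lemma, used in the elementary proof of Gleason's theorem \cite{CKM}.

\begin{proof}[Proof of Lemma \ref{descent}]
The left side decreases with $k$. By compactness it is enough to work near one pair $(u_*,u_*')$. Let $\alpha_*$ be $2\pi$ plus the angle between $u_*$ and $u_*'$, and let $l_*=\log(|u_*'|/|u_*|)<0$. Consider the map
\[
\Xi(\alpha_1,\dots,\alpha_k)=\Big(\sum\alpha_i,\ \sum\log\cos\alpha_i\Big).
\]
Take $k-2$ angles equal to $\alpha_*/(k-2)$, with $k$ so large that their contribution to the second component exceeds $l_*$. Choose the last two angles opposite to each other, so that $\Xi=(\alpha_*,l_*)$. These angles are nonzero and not all equal, so $\Xi$ is a submersion at this point.

Let the $\alpha_i$ be independent and uniform in small intervals around these values. Then the law of $\Xi$ dominates a multiple of Lebesgue measure near $(\alpha_*,l_*)$. Let $u_0$ be uniform in an annulus containing $u_*$ in its interior, let $e$ be a uniform unit vector orthogonal to $u_0$, and put $u_i=\cos\alpha_i\,\mathsf R_{e,\alpha_i}u_{i-1}$. In spherical coordinates about $u_0$, we see that the law of $(u_0,u_k)$ dominates a multiple of Lebesgue measure near $(u_*,u_*')$. By assumption,
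\[
\big(F(u_0)-L^kF(u_k)\big)_+\le L^k\sum_{i=1}^k\mathsf e(u_i,u_{i-1}-u_i).
\]
Each triangle on the right comes from a random splitting. Taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{avg}]
By mollification we may assume that $W$ is smooth in $t$. Let $\Delta_L$ be the Littlewood-Paley projection onto frequencies of size $L\ge1$ in $x$. Put $\rho_L=\Delta_L\int W\,dv$, $\xi=\Delta_L\rho_L$ and $s_0=L^{-4/5}$. The function
\[
\chi(t,x,v)=\int_0^\infty e^{-s/s_0}\,\xi(t-\ep s,x-sv)\,ds
\]
solves $\mathsf T\chi+\chi/s_0=\xi$. Hence
\[
\|\rho_L\|_{L^2}^2=\iiint W\xi=\iiint W\chi/s_0+\iiint W\,\mathsf T\chi .
\]
In Fourier variables, $\hat\chi/s_0=\hat\xi/(1+is_0(\ep\omega+k\cdot v))$. Integrating in $v\in B_R$ gives $\|\chi/s_0\|_{L^2}\le C(s_0L)^{-1/2}\|\rho_L\|_{L^2}$. Each derivative in $v$ costs a factor $s_0L$. Since $H^3(B_R)\subset C^1(B_R)$ and $\|\xi\|_{L^\infty}\le C/\ep$,
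\[
\|\chi\|_{L^2_{t,x}C^1}\le Cs_0(s_0L)^3\|\rho_L\|_{L^2},\qquad\ep\|\chi\|_{L^\infty_{t,x}C^1}\le Cs_0^2L .
\]
Thus $\|\rho_L\|_{L^2}^2\le CL^{-1/10}\|\rho_L\|_{L^2}+CL^{-3/5}$, so $\|\rho_L\|_{L^2}\le CL^{-1/10}$. Summing over dyadic $L$ finishes the proof.
\end{proof}

\end{document}
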